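\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb,mathtools,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}

\begin{document}

\title[The Cardy--Peschel formula in convex domains]{The Cardy--Peschel formula for the critical Ising model in smooth convex domains}
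\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We expand the free energy of the critical square-lattice Ising model in a large, smooth, uniformly convex domain, averaged over the position of the lattice, with an error which vanishes at an algebraic rate. The logarithmic term is the one predicted by Cardy and Peschel and the constant term is the Polyakov--Alvarez anomaly, both with central charge $\frac12$. We also prove a boundary regularity estimate for s-holomorphic functions which is uniform in the slope of the boundary.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and statement of results}

We study the partition function of the critical Ising model with free boundary conditions,
\begin{equation}
\mathcal Z(\Lambda)=\sum_{\sigma\in\{\pm1\}^\Lambda}\exp\Big(\beta_c\sum_{x\sim y}\sigma_x\sigma_y\Big),\qquad \tanh\beta_c=t:=\sqrt2-1 .
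\end{equation}
Here $\Lambda$ is the set of points of $\Z^2$ in a translate of $L\Omega$, the parameter $L$ is large, and
\begin{equation}\label{e.Omega}
\Omega\subset\R^2\ \text{is a bounded convex domain with $C^\infty$ boundary of positive curvature.}
\end{equation}
The problem is to expand $\log\mathcal Z$ far enough to see its universal terms.

In 1988, Cardy and Peschel \cite{CP} predicted that a critical system of central charge $c$, in a smooth domain of Euler characteristic $\chi$, should satisfy
\begin{equation}\label{e.CP}
\log\mathcal Z=(\text{bulk term})\,L^2+(\text{surface term})\,L+\frac{c\chi}6\log L+O(1).
\end{equation}
They gave a second formula for the contribution of a corner. Conformal field theory also predicts that the bounded term depends on the shape of $\Omega$ through the Polyakov--Alvarez anomaly \cite{Al,OPS}.

For the Ising model, the lattice evidence for such expansions comes from geometries adapted to the lattice, as in the exact computations for the torus \cite{FF} and the rectangle \cite{Hu}. For the determinant of the discrete Laplacian, polygons were treated by Kenyon \cite{Ke00}; see also \cite{IK}. The convergence theorems for Ising correlations \cite{CS,CHI} hold in general domains, but they concern ratios of partition functions in a single domain, from which the anomaly cancels. Where they involve unnormalized boundary spins, they require the boundary to be straight nearby \cite{HK}. Galashin \cite{Ga} computed boundary correlations in a disc, for rhombus tilings of regular polygons in place of $\Z^2$. To our knowledge, \eqref{e.CP} has not been established for the Ising model in any smooth planar domain, including the disc.

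A curved boundary presents two difficulties. The first is arithmetic. The number of sites in $\Lambda$ already fluctuates by about $L^{1/2}$ as the domain is translated \cite{Kd}, which is much more than $\log L$. We therefore interpret \eqref{e.CP} after averaging over translations. The second is that the discrete boundary is a staircase whose slope runs through all rational and irrational values. Its contribution, of order $L$, has to be computed to within $o(1)$.

Our main result gives \eqref{e.CP}, with $c=\frac12$ and $\chi=1$, together with the constant term. For a conformal map $\psi$ from the unit disc $\D$ onto $\Omega$, set
\begin{equation}\label{e.A}
\cA(\Omega):=\frac1{48\pi}\int_\D\Big|\frac{\psi''}{\psi'}\Big|^2+\frac1{12}\log|\psi'(0)|
=-\frac14\log\frac{\det(-\Delta_\Omega)}{\det(-\Delta_\D)} .
\end{equation}
The second equality is the Polyakov--Alvarez formula for the zeta-regularized determinant of the Dirichlet Laplacian \cite{OPS}. In particular $\cA(\Omega)$ does not depend on $\psi$.

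\begin{theorem}\label{t.main}
There exist constants $\gamma>0$, $f_b$, $C_0$ and a continuous function $f_s$ on the unit circle such that, for every $\Omega$ satisfying \eqref{e.Omega}, as $L\to\infty$,
\begin{multline*}
\int_{[0,1]^2}\log\mathcal Z\big((L\Omega+u)\cap\Z^2\big)\,du\\
=f_b|\Omega|L^2+L\int_{\partial\Omega}f_s(n)\,ds+\frac1{12}\log L+\cA(\Omega)+C_0+O(L^{-\gamma}),
\end{multline*}
where $n$ is the outer unit normal.
\end{theorem}

\begin{remark}
The constant $f_b$ is Onsager's bulk free energy, and $f_s$ is given by the series \eqref{e.fs}. We do not compute $C_0$ or optimize $\gamma$. Both the convexity and the average over $u$ are used in the proof.
\end{remark}

We now describe the argument. Let $\lambda(x)$, $\lambda(x,y)$, $\lambda(x,y,z)$ be the first, second and third differences of $\log\mathcal Z$ with respect to the addition of lattice points lying exactly on the boundary curve. If the domain is grown one site at a time, the averaged free energy becomes an integral of $\lambda(x)$, which is then needed to precision $o(L^{-2})$. We do not estimate it directly. Differentiating in $L$ produces a sum of $\lambda(x,y)$ over lattice chords, and differentiating the contribution of the short chords once more produces a sum of $\lambda(x,y,z)$ over inscribed lattice triangles. The weights of the three sides of a small triangle cancel to third order. As a result, the universal terms come only from long chords and large triangles, and for these the leading asymptotics suffice.

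Those asymptotics take the form of a two-scale expansion. With $P$ the boundary Poisson kernel,
\begin{align*}
\lambda(x,y)&=A_xA_y\,P(x,y)^2+\text{small error},\\
\lambda(x,y,z)&=4A_xA_yA_z\,P(x,y)P(y,z)P(z,x)+\text{small error},
\end{align*}
where the amplitude $A_x$ is determined, up to a small error, by the staircase near $x$. We show that $A_x$ is close to $\frac12$ unless the normal at $x$ is close to a rational direction of small height. Thus adding a site acts as an insertion of the stress tensor, with a normalization independent of the slope. (A different lattice stress tensor is constructed in \cite{CGS}.) The chords then yield a Schwarzian derivative, the triangles yield the square of the curvature, and together these form the first variation of $\cA$.

The discrete complex analysis we use is that of Smirnov \cite{Sm} and Chelkak and Smirnov \cite{CS}. The regularity theory follows the scheme of Avellaneda and Lin \cite{AL}, in the quantitative form of \cite{AS}. The separation of resonant and nonresonant normals, and the comparison of the amplitude of a boundary kernel with a half-space quantity, are techniques from the homogenization of boundary layers \cite{GVM,AKMP}.

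\subsection{Notations and basic definitions}

We identify $\R^2$ with $\mathbb C$ and write $z\cdot w=\Re(\bar zw)$ and $z\wedge w=\Im(\bar zw)$. On a convex curve, $\tau=in$ is the counterclockwise unit tangent and $\kappa$ is the curvature. If $\phi$ maps a domain $K$ conformally onto a disc or a half-plane, then $S\phi$ is its Schwarzian derivative and
\[
P_K(x,y):=\frac{|\phi'(x)\phi'(y)|}{\pi|\phi(x)-\phi(y)|^2},\qquad x,y\in\partial K .
\]

From now on we work with the normalized partition function
\[
Z(\Lambda):=2^{-|\Lambda|}\sum_\sigma\prod_{x\sim y}(1+t\sigma_x\sigma_y),
\]
and $\langle\cdot\rangle$ is the expectation in $\Lambda$. For $T$ disjoint from $\Lambda$, the \emph{increment} is
\[
\lambda_\Lambda(T):=\sum_{T'\subset T}(-1)^{|T\setminus T'|}\log Z(\Lambda\cup T').
\]
It is bounded by an absolute constant when $1\le|T|\le3$.

Throughout, $K$ is a translate of $L\Omega$ with $L$ large, and $\Lambda$ is \emph{admissible}, meaning that $K\cap\Z^2\subset\Lambda\subset\overline K\cap\Z^2$. A \emph{cell} is a unit square centered on $\Z^2$. Its sides are called \emph{edges} and are identified with their midpoints. Let $D$ be the union of the cells centered on $\Lambda$. Since $\Lambda$ is connected and its rows and columns are intervals, $\partial D$ is a Jordan curve. It lies within distance one of $\partial K$ and has at most $Cr$ edges in any ball of radius $r\ge1$. We put $d(z):=1+\dist(z,\partial K)$.

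Constants $c,C$ and those implicit in $O(\cdot)$ depend only on an upper bound for the curvature of $\partial\Omega$ and on finitely many derivatives of its support function. The exponents $\gamma\in(0,\frac1{10}]$ and $m<\infty$ are absolute, but may change between occurrences. For $\mu\in(0,1]$, the symbol $\cE(\mu)$ stands for any quantity bounded by $C\mu^{-m}L^{-\gamma}$.

\subsection{Outline of the paper}
Section~\ref{s.hol} collects the facts we need about s-holomorphic functions. Section~\ref{s.reg} develops their boundary regularity, and Section~\ref{s.two} deduces the two-scale expansion of the increments. The sums over chords and triangles are evaluated in Section~\ref{s.sum}. The last section integrates the result along a family of domains, which proves Theorem~\ref{t.main}.

\section{Discrete holomorphicity and boundary correlations}\label{s.hol}

A \emph{corner} is a pair $w=(v,u)$ formed by the center $v$ and a vertex $u$ of one cell, and is identified with $\frac12(u+v)$. Fix $\xi_w$ with $\xi_w^2=i(u-v)/|u-v|$. A complex function $F$ on edges is \emph{s-holomorphic} at $w$ if
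\[
X_w(F):=\Re(\xi_wF(e))
\]
is the same for the two sides $e$ of the cell which end at $u$.

Orient a side $e$ of a cell counterclockwise, let $\tau_e=\eta^2$ be its direction, and write $\eta F(e)=b+ia$. At its initial and final corners we may take $\xi=\eta e^{\mp i\pi/8}$. As $t=\tan\frac\pi8$, the corresponding projections are $X^\mp=(b\pm ta)\cos\frac\pi8$. They determine $F(e)$, and
\begin{equation}\label{e.bilin}
\Im\big(F(e)G(e)\tau_e\big)=\sqrt2\big(X^-(F)X^-(G)-X^+(F)X^+(G)\big).
\end{equation}
The solutions of the four relations in the cell $v$ are $F(e)=p_v+\sqrt2q_v\tau_e-\bar q_v\tau_e^2$, with $p_v,q_v\in\mathbb C$. Squaring and summing, we find that for every finite union $U$ of cells in which $F$ is s-holomorphic,
\begin{equation}\label{e.rellich}
\sum_{e\in\partial U}F(e)^2\tau_e=-8\sqrt2\sum_{v\in U}|q_v|^2\le0 .
\end{equation}

Label the edges of $\partial D$ counterclockwise as $e_1,e_2,\dots$, and choose square roots $\eta_j$ of their directions with $|\arg(\eta_{j+1}/\eta_j)|\le\frac\pi4$. Let $\sigma_j$ be the spin of the cell of $D$ adjacent to $e_j$. We write
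\[
\eta_jF(e_j)=b_j(F)+ia_j(F),\qquad M_{jk}:=t\sgn(k-j)\langle\sigma_j\sigma_k\rangle .
\]
The labeling always starts away from the edges under consideration.

\begin{proposition}[{\cite[Section 2]{CS}, \cite{GBK}}]\label{p.known}
For every real vector $a$ there is a unique s-holomorphic $F$ in $D$ with $a(F)=a$, and it satisfies $b(F)=Ma$. For $j_1<\dots<j_{2k}$, we have $t^k\langle\sigma_{j_1}\cdots\sigma_{j_{2k}}\rangle=\Pf(M_{j_rj_s})$.
\end{proposition}

For the $k$-th basis vector, $F$ is the spin observable $i\bar\eta_kZ^{-1}\sum t^{\text{length}}e^{-\frac i2\text{winding}}$, where the sum runs over high-temperature configurations with a path from $e_k$ to $e$. The winding of a path between two boundary edges is deterministic, which gives $b=Ma$; see also \cite{HKZ}. The real part of \eqref{e.rellich} gives uniqueness, as well as the bound
\begin{equation}\label{e.contr}
|b(F)|\le|a(F)|
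\end{equation}
in Euclidean norm. This is closely related to Lis's bound on the Kac--Ward operator \cite{Li}.

We also use the discrete Cauchy kernel of Kenyon \cite{Ke02}; see \cite{CS,CHI} for the present formulation. For every corner $w$ there is a function $\cC_w$ on all edges, s-holomorphic at every corner except $w$, with
\[
\cC_w(e)=\frac{\xi_w}{2\pi(e-w)}+O(|e-w|^{-2}).
\]
If $F$ is s-holomorphic in $U$ and $w$ is a corner of $U$, then
\begin{equation}\label{e.cauchy}
X_w(F)=\Im\sum_{e\in\partial U}F(e)\cC_w(e)\tau_e .
\end{equation}
Indeed, summing \eqref{e.bilin} over the cells shows that the right side is a fixed multiple of $X_w(F)$, and constant functions on large squares identify the multiple. Consequently, for edges $e$ of $U$,
\begin{equation}\label{e.cauchy2}
|F(e)|\le C\sum_{e'\in\partial U}\frac{|F(e')|}{1+|e-e'|},\qquad
|F(e)-g(e)|\le C\sum_{e'\in\partial U}\frac{|F(e')|}{|e-e'|^2},
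\end{equation}
where $g(z):=\frac1{2\pi i}\sum_{e'\in\partial U}F(e')\tau_{e'}/(e'-z)$ and the second bound requires $\dist(e,\partial U)\ge2$. Averaging the first bound over concentric squares shows that $|F(e)|$ is at most $C$ times the mean of $|F|$ on any ball in $U$ centered at $e$. Combining it with \eqref{e.contr} gives, for $F$ s-holomorphic in $D$,
\begin{equation}\label{e.global}
|F(e)|\le C|a(F)|\,d(e)^{-1/2}.
\end{equation}

Finally, we recall the primitive $H=\Im\int F^2dz$ of \cite{Sm} and \cite[Section 3]{CS}. On a simply connected set, it is defined at centers and vertices by $H(v)-H(u)=\sqrt2X_{(v,u)}(F)^2\ge0$. Its increments along and across an edge $e$ are $\Im(F(e)^2\Delta z)$. By \eqref{e.rellich}, $H$ is subharmonic on centers. By the same identity for $iF$ on dual cells, it is superharmonic on interior vertices. If $a(F)=0$ on an arc of $\partial D$, we normalize $H$ to vanish at the vertices of the arc. Then $b_j^2=2tH(v)$ for the cell $v$ adjacent to $e_j$. Hence subharmonicity persists at these cells, provided each boundary edge is counted as a bond of conductance $2t$ to a point where $H=0$.

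\section{Boundary regularity of s-holomorphic functions}\label{s.reg}

In this section we expand solutions to second order at a boundary point, with no assumption on the slope there.

Fix $x\in\partial K$ and write $B_r=B(x,r)$. Let $\phi_x$ map $K$ onto the upper half-plane, with $\phi_x(x)=0$, $|\phi_x'(x)|=1$, and the centroid of $K$ sent to the imaginary axis. By the Kellogg--Warschawski theorem, $|\phi_x'(z)-\bar\tau(x)|\le C|z-x|/L$ in $B_{R_*}$, where $R_*=cL$ with $c$ small. All radii below lie between a large constant and $R_*$.

Let $\cS_r$ be the real vector space of s-holomorphic functions in $D\cap B_r$ with $a(F)=0$ on $\partial D\cap B_r$, and put
\[
\|F\|_r=\|F\|_{x,r}:=r^{-2}\sum_{e\in D\cap B_r}|F(e)| .
\]
A \emph{continuum solution at scale $r$} is a function $f=\sqrt{\phi_x'}\,\hat f\circ\phi_x$, where $\hat f$ is bounded and holomorphic in $\{|\zeta|<r/25\}$ and real on the real axis. At an edge outside $K$, we evaluate $f$ at the nearest point of $\overline K$. Cauchy's estimates and a comparison of sums with integrals give
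\begin{equation}\label{e.jet}
|\hat f(0)|+r|\hat f'(0)|\le C\|f\|_{r/50}+Cr^{-1}\sup|\hat f| .
\end{equation}

\begin{lemma}\label{l.sup}
Every $F\in\cS_r$ satisfies $\sup_{B_{r/2}}|F|\le C\|F\|_r$.
\end{lemma}

\begin{proof}
Suppose first that $\sum_{B_r}|F|^2\le r^2$. For some radius in $[r/2,3r/4]$, the sum of $|F|^2$ within bounded distance of the corresponding circle is at most $Cr$. So $|H|\le Cr$ near this circle. The maximum principle bounds $H$ from above at centers and from below at vertices. Since $H(v)\ge H(u)$ at every corner, we get $|H|\le Cr$ in $B_{r/2}$.

At $x_1\in\partial K\cap B_{r/4}$, take tangential and normal coordinates $(s,y)$ with $K\subset\{y>0\}$. The polynomial $h=y+(s^2-y^2)/r$ is discrete harmonic, has bounded gradient in $B(x_1,r/4)$, and is at least $(s^2+y^2)/r$ on the part of this ball in $K$. For large $C$, the function $C(h+C)$ is therefore a barrier, including at the boundary cells. It follows that $|H|\le Cd$ in $B_{r/5}$.

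Where $d$ is bounded, this bounds the $X_w(F)$ and hence $F$. At any other edge $e\in B_{r/20}$, Caccioppoli's inequality for sub- and superharmonic functions gives $\sum|\nabla H|^2\le Cd(e)^2$ over $B(e,d(e)/4)$. The squares of the two increments of $H$ at an edge add up to $|F|^4$, so the interior mean value bound gives $|F(e)|\le C$.

By covering, the supremum of $|F|$ on half of any ball in $B_r$ is thus bounded by its quadratic mean on that ball. The usual interpolation and absorption argument replaces the quadratic mean by the $L^1$ mean.
\end{proof}

\begin{lemma}\label{l.approx}
To each $F\in\cS_r$ one can associate, linearly, a continuum solution $f_r$ at scale $r$ with
\begin{equation}\label{e.approx}
\sup|\hat f_r|\le C\|F\|_r,\qquad \|F-f_r\|_{r/50}\le Cr^{-1/10}\|F\|_r .
\end{equation}
Moreover, if $|e-x|$ and $d(e)$ are both comparable to $r^{3/4}$, then
\begin{equation}\label{e.bc}
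\big|\Im\big(F(e)\sqrt{\tau(x)}\big)\big|\le Cr^{-1/8}\|F\|_r .
\end{equation}
\end{lemma}

\begin{proof}
Normalize so that $\|F\|_r=1$. Let $g$ be the function in \eqref{e.cauchy2} for the cells of $D$ centered in a square of side $r/2$ around $x$. By Lemma~\ref{l.sup}, in the part of $K\cap B_{r/5}$ where $d\ge C$, we have $|F-g|+|g'|\le C/d$ and $|g|\le C$. Put $\hat g=(g/\sqrt{\phi_x'})\circ\phi_x^{-1}$ and $\delta=r^{1/2}$.

\emph{Step 1.} We derive the boundary condition. For an interval $I\subset[-r/10,r/10]$, apply \eqref{e.rellich} to the cells of $D$ whose centers are sent by $\phi_x$ into $I\times[0,\delta]$. The edges on $\partial D$ contribute $\sum b_j^2\ge0$, and the lateral edges contribute $O(\delta)$. On the top side we replace $F$ by $g$, at a cost $O(r/\delta)$. Therefore
\[
\dist\Big(\int_{I+i\delta}\hat g^2\,d\zeta,\ [0,\infty)\Big)\le Cr^{1/2}.
\]
Let $|s|\le r/20$. Up to $O(y/r)$, the value $\hat g^2(s+i\delta+iy)$ is the Poisson integral of $\hat g^2$ over $[s-r/20,s+r/20]+i\delta$. The truncated Poisson kernel is a positive superposition of indicators of intervals, of total weight $1/(\pi y)$. Hence this value is within $C(y/r+r^{1/2}/y)$ of $[0,\infty)$. For $y$ comparable to $r^{3/4}$, taking square roots gives $|\Im\hat g|\le Cr^{-1/8}$. This proves \eqref{e.bc}.

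\emph{Step 2.} With $y=r^{3/4}$, define
\[
\hat f_r(\zeta):=\hat g(\zeta+iy)-\frac1\pi\int_{-r/20}^{r/20}\frac{\Im\hat g(s+iy)}{s-\zeta}\,ds .
\]
This function is real on $(-r/20,r/20)$ and extends by reflection. The integral is at most $Cr^{-1/8}\log(r/\Im\zeta)$. So $|\hat f_r|$ has bounded mean on $\{|\zeta|<r/20\}$, and is bounded on $\{|\zeta|<r/25\}$. At edges with $d\ge r^{7/8}$, the bound on $g'$ gives $|F-f_r|\le Cr^{-1/8}\log r$. The remaining edges are a fraction $O(r^{-1/8})$ of the total, and \eqref{e.approx} follows.
\end{proof}

We next introduce the Green function. For a corner $w$ of $D$, let $\Psi_w:=\cC_w-E_w$, where $E_w$ is s-holomorphic in $D$ and $a(E_w)=a(\cC_w)$. By \eqref{e.bilin} and \eqref{e.cauchy}, every s-holomorphic $F$ in $D$ satisfies
\begin{equation}\label{e.green}
X_w(F)=\sum_ja_j(F)\,b_j(\Psi_w).
\end{equation}
Its continuum analogue, for any conformal map $\phi$ of $K$ onto the upper half-plane, is
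\begin{equation}\label{e.k}
k_w(z):=\frac{\sqrt{\phi'(z)}}{2\pi}\bigg(\frac{\xi_w\sqrt{\phi'(w)}}{\phi(z)-\phi(w)}+\frac{\overline{\xi_w\sqrt{\phi'(w)}}}{\phi(z)-\overline{\phi(w)}}\bigg).
\end{equation}

\begin{lemma}\label{l.green}
If $|w-x|\ge2r$, then $\Psi_w\in\cS_r$ and
\begin{equation}\label{e.gbound}
\|\Psi_w\|_r\le Cr^{-1}+C(r\,d(w))^{-1/2}.
\end{equation}
If in addition $r,d(w)\ge\mu L$, then $\|\Psi_w-k_w\|_r=L^{-1}\cE(\mu)$. If $d(w),d(e),|e-w|\ge\mu L$, then
\begin{equation}\label{e.gconv}
|\Psi_w(e)-k_w(e)|\le C\mu^{-2}L^{-9/8}.
\end{equation}
\end{lemma}

\begin{proof}
Since $|a(\cC_w)|\le Cd(w)^{-1/2}$, the bound \eqref{e.global} gives
\begin{equation}\label{e.Ew}
|E_w(e)|\le C(d(w)d(e))^{-1/2},
\end{equation}
and \eqref{e.gbound} follows. This also gives \eqref{e.gconv} when $\mu\le L^{-1/8}$.

For larger $\mu$, put $R=c\mu L$. Let $\Gamma$ be a level line of the modulus of the Riemann map of $K$ onto $\D$, at distance comparable to $R^{3/4}$ from $\partial K$. Let $g$ be the function in \eqref{e.cauchy2} for $E_w$ and $D$. By \eqref{e.contr}, $|E_w-g|+|g'|\le CR^{-1/2}d^{-3/2}$. The function
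\[
h(z):=\frac{\xi_w}{2\pi(z-w)}-g(z)-k_w(z)
\]
is holomorphic inside $\Gamma$. Apply \eqref{e.bc} to $\Psi_w$ at scale $R$ around each boundary point. As $k_w\sqrt\tau$ is real on $\partial K$ and $|k_w'|\le CR^{-2}$ nearby, we get $|\Im(h\sqrt{\tau_\Gamma})|\le CR^{-9/8}$ on $\Gamma$. Since $\oint_\Gamma h^2dz=0$, the real and imaginary parts of $h\sqrt{\tau_\Gamma}$ have equal $L^2$ norms. Cauchy's formula now gives $|h(e)|\le CR^{-9/8}(L/d(e))^{1/2}$, which yields \eqref{e.gconv}.

For the estimate in norm, use \eqref{e.gconv} with $\mu L^{-1/32}$ in place of $\mu$ where $d(e)\ge\mu L^{31/32}$, and use \eqref{e.Ew} elsewhere.
\end{proof}

For $F\in\cS_r$ and $i\in\{0,1\}$, define the linear functionals $\alpha_i(r;F):=\hat f_r^{(i)}(0)$. By \eqref{e.jet}, any continuum solution $f$ at scale $r$ satisfies
\begin{equation}\label{e.compare}
r^i\big|\alpha_i(r;F)-\hat f^{(i)}(0)\big|\le C\|F-f\|_{r/50}+Cr^{-\gamma}\big(\|F\|_r+\sup|\hat f|\big).
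\end{equation}
Fix two edges of $\partial D$ within distance one of $x$, and let $b_x(F)\in\R^2$ be the corresponding entries of $b(F)$.

\begin{proposition}\label{p.exp}
There exist $r_0\le C$, functions $F_0,F_1\in\cS_{R_*}$, and a positively oriented orthonormal basis $(m^0_x,m^1_x)$ of $\R^2$ with $m_x^1\cdot b_x(F_0)=0$, such that the following holds. Put $\rho_x^i:=m_x^i\cdot b_x(F_i)$. For $r_0\le r\le R\le R_*$, $i,j\in\{0,1\}$ and $F\in\cS_R$,
\begin{gather}
\|F_i\|_r\le Cr^i,\qquad\alpha_j(r;F_i)=\delta_{ij}+O(r^{i-j-\gamma}),\label{e.ref}\\
m_x^i\cdot b_x(F)=\rho_x^i\,\alpha_i(R;F)+O(R^{-i-\gamma}\|F\|_R).\label{e.exp}
\end{gather}
Moreover, there is $\beta_0$, independent of $r$, with $|\beta_0|\le C\|F\|_R$ and
\begin{equation}\label{e.first}
\|F-\beta_0F_0\|_r\le C\frac rR\|F\|_R .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{e.approx}, \eqref{e.compare} and Taylor's formula, for $r\le r'\le2r$ and small $\ep>0$,
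\begin{gather}
|\alpha_i(r;F)-\alpha_i(r';F)|\le Cr^{-i-\gamma}\|F\|_{r'},\label{e.it1}\\
\|F\|_{\ep r}\le C|\alpha_0(r;F)|+C\ep r|\alpha_1(r;F)|+(C\ep^2+C_\ep r^{-\gamma})\|F\|_r .\label{e.it2}
\end{gather}

\emph{Step 1.} We claim that if $r_0$ is large, then for $r_0\le r\le R$, with $C$ independent of $r_0$,
\begin{align}
\alpha_0(r_0;F)=0&\implies\|F\|_r\le C(r/R)\|F\|_R,\label{e.van1}\\
\alpha_0(r_0;F)=\alpha_1(r_0;F)=0&\implies\|F\|_r\le C(r/R)^{3/2}\|F\|_R.\label{e.van2}
\end{align}
In the first case let $N=\sup_{r_0\le r\le R}\|F\|_r/r$. Sum \eqref{e.it1} over dyadic scales, upward from $r_0$ for $i=0$ and downward from $R$ for $i=1$. This gives
\[
|\alpha_0(r;F)|\le CNr^{1-\gamma},\qquad|\alpha_1(r;F)|\le C\|F\|_R/R+CNr^{-\gamma}.
\]
By \eqref{e.it2}, $N\le C_\ep\|F\|_R/R+(C\ep+C_\ep r_0^{-\gamma})N$. We absorb the last term by choosing $\ep$ and then $r_0$.

In the second case let $N=\sup\|F\|_r/r^{3/2}$. Summing upward gives $r^i|\alpha_i(r;F)|\le CNr^{3/2-\gamma}$ for both values of $i$. Hence $N\le C_\ep\|F\|_R/R^{3/2}+(C\ep^{1/2}+C_\ep r_0^{-\gamma})N$, and we conclude in the same way.

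\emph{Step 2.} We construct $F_0$ and $F_1$. Let $w,w'$ be opposite corners of a cell containing the centroid, so that $\xi_{w'}=\pm i\xi_w$. By \eqref{e.k}, Lemma~\ref{l.green} and \eqref{e.compare}, the vectors $(\alpha_0,L\alpha_1)$ at scale $R_*$ of $L\Psi_w$ and $L\Psi_{w'}$ form a bounded matrix with bounded inverse. Linear combinations thus give $G_0,G_1\in\cS_{R_*}$ with $\|G_i\|_{R_*}\le CL^i$ and $\alpha_j(R_*;G_i)=\delta_{ij}$.

Take $F_0=G_0$. It satisfies \eqref{e.ref} by Lemma~\ref{l.sup} and \eqref{e.it1}, so $\alpha_0(r_0;F_0)\ge\frac12$ for large $r_0$. Take $F_1=G_1-\beta F_0$, where $\beta=O(L)$ is chosen so that $\alpha_0(r_0;F_1)=0$. Then $\|F_1\|_r\le Cr$ by \eqref{e.van1}. Since $\alpha_1(R_*;F_1)=1$, the rest of \eqref{e.ref} follows from \eqref{e.it1}. We fix $r_0$ so large that also $\alpha_1(r_0;F_1)\ge\frac12$.

\emph{Step 3.} Let $\|F\|_R=1$, and write $F=\beta_0F_0+\beta_1F_1+F_2$ with $\alpha_0(r_0;F_2)=\alpha_1(r_0;F_2)=0$. Lemma~\ref{l.sup} gives $|\beta_0|\le C$. Then \eqref{e.van1} gives \eqref{e.first}, and so $|\beta_1|\le C/R$. By \eqref{e.van2}, $\|F_2\|_r\le C(r/R)^{3/2}$. Therefore
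\[
b_x(F)=\beta_0b_x(F_0)+\beta_1b_x(F_1)+O(R^{-3/2}),
\]
while \eqref{e.it1} and \eqref{e.ref} give $\beta_i=\alpha_i(R;F)+O(R^{-i-\gamma})$. This proves \eqref{e.exp}.
\end{proof}

\section{Two-scale expansion of the increments}\label{s.two}

Let $x\in(\partial K\cap\Z^2)\setminus\Lambda$. By strict convexity, $x$ has at most two neighbors in $\Lambda$. If it has two, we call it a \emph{notch}. Its cell then meets $\partial D$ in two consecutive edges, with labels $x'$ and $x''=x'+1$. We apply Proposition~\ref{p.exp} to these edges and define
\[
\theta_x:=\frac t{1+tM_{x'x''}},\qquad A_x:=\theta_x\rho_x^0\rho_x^1,\qquad J:=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
If $x$ is not a notch we set $A_x=0$. The amplitudes $A_x$ are bounded. By \eqref{e.exp}, with the $\alpha_i$ taken at scale $R$,
\begin{equation}\label{e.wedge}
b_x(F)\wedge b_x(G)=\rho^0_x\rho^1_x\big(\alpha_0(F)\alpha_1(G)-\alpha_1(F)\alpha_0(G)\big)+O\big(R^{-1-\gamma}\|F\|_R\|G\|_R\big).
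\end{equation}

We first show that the amplitude is local.

\begin{lemma}\label{l.local}
Let $(K,\Lambda)$ and $(\widetilde K,\widetilde\Lambda)$ be admissible, at scales $L,\widetilde L\ge\ell^2$. Suppose that $x$ lies on both boundary curves and that $\Lambda$ and $\widetilde\Lambda$ agree in $B(x,2\ell)$. Then $M-\widetilde M=O(\ell^{-1/2})$ for pairs of edges in $B(x,\ell/2)$, and $|A_x-\widetilde A_x|\le C\ell^{-\gamma}$.
\end{lemma}

\begin{proof}
The space $\cS_\ell$ is common to both domains. The difference of the two functions whose data $a$ is a given basis vector belongs to it, and has norm $O(\ell^{-1/2})$ by \eqref{e.global}. Lemma~\ref{l.sup} gives the first claim.

The two tangents at $x$ differ by $O(1/\ell)$, and so do $\phi_x'$ and $\widetilde\phi_x'$ in $B_\ell$. By \eqref{e.approx} and \eqref{e.compare}, $\alpha_i(\ell;F)-\widetilde\alpha_i(\ell;F)=O(\ell^{-i-\gamma}\|F\|_\ell)$. Apply \eqref{e.wedge} in the second domain to the functions $F_0,F_1$ of the first. By \eqref{e.ref}, this gives $\rho_x^0\rho_x^1=\widetilde\rho_x^{\,0}\widetilde\rho_x^{\,1}+O(\ell^{-\gamma})$.
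\end{proof}

We call a unit vector $n$ \emph{resonant} if $|p\cdot n|<L^{-1/2}$ for some $p\in\Z^2$ with $0<|p|\le2L^{1/10}$. A boundary point is resonant if its normal is. The resonant vectors are covered by $O(L^{1/5})$ arcs of length $O(L^{-1/2})$.

\begin{lemma}\label{l.half}
If $x$ is not resonant, then $A_x=\frac12+O(L^{-\gamma})$.
\end{lemma}

\begin{proof}
We compare the discrete and continuous variations of the Green function in a growing disc.

\emph{Step 1.} Let $\Psi^+_w$ be the Green function after a notch $x$ has been added. Apply Proposition~\ref{p.known} to the new cell alone. There $a=0$ on the two free sides, and the other two sides have the opposite orientation in $\partial D$. In terms of the boundary data for $D$, we obtain $a_x(\Psi_w^+)=tJb_x(\Psi_w^+)$. The difference $\Psi_w^+-\Psi_w$ is s-holomorphic in $D$, and its data $a$ vanish elsewhere. Hence
\[
b_x(\Psi^+_w)-b_x(\Psi_w)=M_{x'x''}Ja_x(\Psi_w^+)=-tM_{x'x''}b_x(\Psi_w^+).
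\]
By \eqref{e.green},
\begin{equation}\label{e.had}
X_{w'}(\Psi_w^+-\Psi_w)=\theta_x\,b_x(\Psi_{w'})\wedge b_x(\Psi_w).
\end{equation}
The same computation shows that adding a site with one neighbor does not change $\Psi_w$ in $D$.

\emph{Step 2.} Let $n$ be orthogonal to no nonzero lattice vector. If $K$ is a disc whose radius tends to infinity and $n(x)\to n$, then $\Lambda-x$ converges locally to $\{p:p\cdot n<0\}$. By Lemma~\ref{l.local}, $A_x$ converges to a limit $A(n)$.

Fix distinct $z,z'\in\D$, and corners $w,w'$ of fixed orientations within distance one of $Lz,Lz'$. For $1\le s\le2$, let $k_z,k_{z'}$ be the kernels \eqref{e.k} of the disc $s\D$. Let $g,h$ be the real functions $k_z\sqrt\tau$, $k_{z'}\sqrt\tau$ on its boundary, and let a dot denote the derivative in arclength. Add the sites with $L\le|x|<s_1L$ in order of increasing modulus and sum \eqref{e.had}. By \eqref{e.wedge}, \eqref{e.compare}, Lemma~\ref{l.green} and dominated convergence,
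\[
\Big[\Re\big(\xi_{w'}k_z(z')\big)\Big]_{s=1}^{s=s_1}=\int_1^{s_1}\int_{s\partial\D}A(n)\,(h\dot g-\dot hg).
\]
On the other hand, differentiating the boundary condition in $s$ gives $\Im(\partial_sk_z\sqrt\tau)=\dot g$. By the residue theorem,
\[
\Re\big(\xi_{w'}\partial_sk_z(z')\big)=\Im\oint(\partial_sk_z)\,k_{z'}\,d\zeta=\int_{s\partial\D}h\dot g=\frac12\int_{s\partial\D}(h\dot g-\dot hg).
\]
So $A-\frac12$ is orthogonal to $h\dot g-\dot hg$ on the unit circle. There $g(e^{iu})=\frac1\pi\Re\big(\xi_w\sqrt{ie^{iu}}/(e^{iu}-z)\big)$, and similarly for $h$. Varying $\xi_w,\xi_{w'}$ and expanding in $z,z'$, we may replace $g,h$ by $e^{iku},e^{ilu}$ for any half-integers $k,l$. All Fourier coefficients of $A-\frac12$ therefore vanish, and $A=\frac12$ almost everywhere.

\emph{Step 3.} Let $x$ be nonresonant and $\ell=L^{1/10}$. As $\ell^2/L$ is much smaller than $L^{-1/2}$, the set $\Lambda-x$ agrees in $B(0,2\ell)$ with $\{p:p\cdot n<0\}$ for every $n$ close enough to $n(x)$. Choose such an $n$ with $A(n)=\frac12$, and apply Lemma~\ref{l.local} to $K$ and a very large disc.
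\end{proof}

\begin{proposition}\label{p.incr}
Let $x,y,z\in(\partial K\cap\Z^2)\setminus\Lambda$ be distinct, and let $r$ and $R$ be their smallest and largest mutual distances. Then
\begin{equation}\label{e.bounds}
|\lambda_\Lambda(x,y)|\le C|x-y|^{-4},\qquad|\lambda_\Lambda(x,y,z)|\le Cr^{-2}R^{-4}.
\end{equation}
If the points involved are nonresonant and at mutual distances at least $\mu L$, then
\begin{align}
\lambda_\Lambda(x,y)&=\tfrac14P_K(x,y)^2+L^{-4}\cE(\mu),\label{e.two}\\
\lambda_\Lambda(x,y,z)&=\tfrac12P_K(x,y)P_K(y,z)P_K(z,x)+L^{-6}\cE(\mu).\label{e.three}
\end{align}
The statements about $x,y$ do not require a third point.
\end{proposition}

\begin{proof}
The first bound is trivial at bounded distance. For bounded $r$ the second follows from the first, since $\lambda_\Lambda(x,y,z)=\lambda_{\Lambda\cup\{x\}}(y,z)-\lambda_\Lambda(y,z)$. So we assume that all distances are large. The increments then vanish unless all the points are notches.

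\emph{Step 1.} Summing over the new spins gives
\[
Z(\Lambda\cup T)/Z(\Lambda)=\Big\langle\prod_{x\in T}(1+t^2\sigma_{x'}\sigma_{x''})\Big\rangle .
\]
Divide each factor by its mean, and let $u_{xy},u_{xyz}$ be the joint cumulants of the resulting variables. Let $M_{xy}$ denote the $2\times2$ blocks of $M$. The Pfaffian formula gives
\begin{equation}\label{e.cum}
u_{xy}=-\theta_x\theta_y\det M_{xy},\qquad u_{xyz}=-\theta_x\theta_y\theta_z\tr(JM_{xy}JM_{yz}JM_{zx}),
\end{equation}
and by definition
\begin{equation}\label{e.log}
\lambda_\Lambda(x,y)=\log(1+u_{xy}),\qquad
\lambda_\Lambda(x,y,z)=\log\frac{1+u_{xy}+u_{yz}+u_{zx}+u_{xyz}}{(1+u_{xy})(1+u_{yz})(1+u_{zx})}.
\end{equation}
We may compute \eqref{e.cum} with the entries $M^{ij}_{xy}:=m^i_x\cdot M_{xy}m_y^j$.

\emph{Step 2.} We prove the bounds. Let $U_y^j$ be the s-holomorphic function whose data $a$ equal $m_y^j$ on the two edges of $y$ and vanish elsewhere. By Proposition~\ref{p.known} and \eqref{e.green},
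\begin{equation}\label{e.dual}
M_{xy}^{ij}=m_x^i\cdot b_x(U_y^j),\qquad X_w(U_y^j)=m_y^j\cdot b_y(\Psi_w).
\end{equation}
Let $s=c|x-y|$. For $w\in B(x,2s)$, \eqref{e.exp} at $y$ and \eqref{e.gbound} give
\begin{equation}\label{e.U}
|X_w(U^j_y)|\le Cs^{-j}(s\,d(w))^{-1/2}.
\end{equation}
Thus $\|U_y^j\|_{x,s}\le Cs^{-1-j}$, and \eqref{e.exp} at $x$ gives $|M_{xy}^{ij}|\le C|x-y|^{-1-i-j}$. In particular $|u_{xy}|\le C|x-y|^{-4}$.

Now suppose $r=|x-y|$. A term of the trace containing $M^{ij}_{xy}$ is $O(r^{-1-i-j}R^{-5+i+j})$. This suffices unless $i=j=1$ and $r\le cR$. The two terms with $i=j=1$ add up to
\[
\pm M_{xy}^{11}\big(M_{yz}^{00}M_{xz}^{01}-M_{yz}^{01}M_{xz}^{00}\big).
\]
By \eqref{e.first} and Lemma~\ref{l.sup}, in $B(x,2r)$ we have $U_z^k=\beta^kF_0+O(rR^{-2-k})$, with $|\beta^k|\le CR^{-1-k}$ and $|F_0|\le C$. The leading terms in the parenthesis cancel, leaving $O(rR^{-4})$. Hence $|u_{xyz}|\le Cr^{-2}R^{-4}$. By \eqref{e.log},
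\[
\lambda_\Lambda(x,y)=u_{xy}+O(|x-y|^{-8}),\qquad\lambda_\Lambda(x,y,z)=u_{xyz}+O(r^{-4}R^{-4}),
\]
which proves \eqref{e.bounds}.

\emph{Step 3.} We prove the asymptotics. Fix one map $\phi$ onto the upper half-plane, finite at the points considered. Write continuum solutions as $f=\sqrt{\phi'}\,\check f\circ\phi$. There is a matrix $T_x$ sending $(\check f,\check f')(\phi(x))$ to $(\rho^0_x\hat f(0),\rho^1_x\hat f'(0))$, and the chain rule gives $\det T_x=\rho_x^0\rho_x^1|\phi'(x)|^2$.

For real $\zeta$, we have $\check k_w(\zeta)=\frac1\pi\Re\big(\xi_w\sqrt{\phi'(w)}/(\zeta-\phi(w))\big)$. Apply \eqref{e.exp}, \eqref{e.compare} and Lemma~\ref{l.green} to the second identity in \eqref{e.dual}. Where $d(w)\ge\nu L$, with $\nu\le c\mu$, this identifies $X_w(U_y^j)$ up to $L^{-1-j}\cE(\nu)$. For the other corners we use \eqref{e.U}, and we take $\nu/\mu$ to be a small negative power of $L$. It follows that $U^j_y$ is within $L^{-1-j}\cE(\mu)$, in the norm $\|\cdot\|_{x,s}$, of
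\[
\sum_{l=0}^1(T_y)_{jl}\,\partial_\zeta^l\frac{\sqrt{\phi'}}{\pi(\zeta-\phi)}\Big|_{\zeta=\phi(y)} .
\]
Applying \eqref{e.exp} and \eqref{e.compare} at $x$ then gives
\[
M_{xy}^{ij}=\big(T_xN_{\phi(y)-\phi(x)}T_y^{\mathsf T}\big)_{ij}+L^{-1-i-j}\cE(\mu),\qquad
N_\delta:=\frac1\pi\begin{pmatrix}\delta^{-1}&-\delta^{-2}\\ \delta^{-2}&-2\delta^{-3}\end{pmatrix}.
\]
We have $\det N_\delta=-\pi^{-2}\delta^{-4}$. If $\delta_1+\delta_2+\delta_3=0$, then
\[
\tr(JN_{\delta_1}JN_{\delta_2}JN_{\delta_3})=\frac{2+2\sum_{i\ne j}\delta_i/\delta_j}{\pi^3(\delta_1\delta_2\delta_3)^2}=\frac{-4}{\pi^3(\delta_1\delta_2\delta_3)^2}.
\]
Since $T^{\mathsf T}JT=(\det T)J$, the main terms of \eqref{e.cum} are $A_xA_yP_K(x,y)^2$ and $4A_xA_yA_z$ times the product of the three Poisson kernels. Lemma~\ref{l.half} completes the proof.
\end{proof}

\section{Summation over chords and triangles}\label{s.sum}

Let $V$ be a smooth function on $\partial\Omega$. We also regard $V$ and $\kappa$ as functions of the angle $\arg\tau$, and constants may now depend on finitely many derivatives of $V$. The first variation of the averaged free energy will be expressed through
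\[
I(L):=\int_{\partial\Omega}V(x)\,\lambda_{L(\Omega-x)\cap\Z^2}(0)\,ds(x).
\]

For $p\in\Z^2\setminus\{0\}$ with $|p|\le cL$, there is a unique short counterclockwise arc of $\partial\Omega$, from $x$ to $y$, with $y-x=p/L$. Put
\[
K_L(p):=L(\Omega-x),\qquad\lambda_L(p):=\lambda_{K_L(p)\cap\Z^2}(0,p).
\]
As $L\to\infty$, the set $K_L(p)\cap\Z^2$ converges locally to the set of lattice points which satisfy $p\wedge q>0$ or lie strictly between $0$ and $p$. By the Pfaffian formula and Lemma~\ref{l.local}, $\lambda_L(p)$ has a limit $\lambda_\infty(p)$, independent of $\Omega$. It is even in $p$, and is $O(|p|^{-4})$ by \eqref{e.bounds}.

\begin{proposition}\label{p.sum}
Let $\phi$ map $\Omega$ conformally onto $\D$, and set
\[
B:=\sum_{p\ne0}|p|V(\arg p)\lambda_\infty(p),\qquad
Q:=\frac1{24\pi}\int_{\partial\Omega}V\big(\kappa^2+\Re(\tau^2S\phi)\big)\,ds .
\]
There is a constant $I_\infty$ such that $I(L)=I_\infty-BL^{-1}+QL^{-2}+O(L^{-2-\gamma})$.
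\end{proposition}

\begin{proof}
\emph{Step 1.} We begin with a reduction. By a homothet of $\partial\Omega$ we mean a curve $L\partial\Omega+u$ with $L>0$. Two distinct homothets meet in at most two points, so three points lie on at most one. We may assume that no homothet contains four lattice points. Indeed, for a given quadruple and a bound on $L$, the shapes for which this fails form a closed set in $C^\infty$. This set has empty interior, as one sees by perturbing the curve near the fourth point. By Baire's theorem the good shapes are dense. Our estimates are uniform, and $B$, $Q$ and $I(L)$ are continuous in the shape. (For $I(L)$, note that the origin is the only lattice point of $L(\partial\Omega-x)$ for all but finitely many $x$.)

For fixed $x$, the set $L(\Omega-x)$ increases with $L$, and a site $p$ enters it at a time $L_p$. For almost every $x$ these times are distinct. Hence
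\begin{equation}\label{e.dI}
\int_{L_1}^{L_2}L^2\,dI(L)=\int_{\partial\Omega}V(x)\sum_{p:\,L_1\le L_p<L_2}L_p^2\,\lambda_{L_p(\Omega-x)\cap\Z^2}(0,p)\,ds(x).
\end{equation}
We evaluate this for $L_0\le L_1\le L_2\le4L_0$. Let $\mu=L_0^{-\ep}$, with $\ep>0$ to be chosen, and $\ell=\mu L_0$. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We split \eqref{e.dI} into a long and a short part by inserting $1-\chi(|p|/\ell)$ and $\chi(|p|/\ell)$.

\emph{Step 2.} We treat the long chords. The resonant $x$ have measure $O(L_0^{-3/10})$. For given $x$, the sites $p$ for which $x+p/L_p$ is resonant lie in $O(L_0^{1/5})$ sectors of angle $O(L_0^{-1/2})$, so there are $O(L_0^{2-3/10})$ of them. By \eqref{e.bounds}, both kinds of terms contribute $\cE(\mu)$. On the others we use \eqref{e.two}.

The resulting summand is $O(\mu^{-m}L_0^{-2})$, and its gradient in $p$ is $O(\mu^{-m}L_0^{-3})$. It is summed over the difference of two convex sets. We may therefore replace the sum by an integral, with error $\cE(\mu)$. In the coordinates $p=L(y-x)$, $y\in\partial\Omega$, the area element is $L\,(y-x)\cdot n(y)\,ds(y)\,dL$. So the long part equals
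\begin{equation}\label{e.long}
\int_{L_1}^{L_2}\frac{dL}{4L}\iint V(x)\Big(1-\chi\Big(\frac{L|y-x|}\ell\Big)\Big)P_\Omega(x,y)^2\,(y-x)\cdot n(y)\,ds(y)\,ds(x)+\cE(\mu).
\end{equation}
The integral in $y$ is a contour integral, because
\[
\pi^2P_\Omega(x,y)^2\,(y-x)\cdot n(y)\,ds(y)=\Re\Big(i\tau(x)^2\frac{\phi'(x)^2\phi'(y)^2}{(\phi(y)-\phi(x))^4}(y-x)\,dy\Big).
\]
The fraction equals $(y-x)^{-4}\big(1+\frac13S\phi(x)(y-x)^2+O(|y-x|^3)\big)$. Deform $\partial\Omega\setminus B(x,\delta)$ to the arc $\Omega\cap\partial B(x,\delta)$. Its endpoints are $x\pm\delta\tau(x)e^{i\vartheta_\pm}$, where $\vartheta_\pm=O(\delta)$ and $\vartheta_+-\vartheta_-=\kappa(x)\delta+O(\delta^3)$. We obtain
\[
\pi^2\int_{|y-x|>\delta}P_\Omega(x,y)^2\,(y-x)\cdot n(y)\,ds(y)=\frac{\kappa(x)}\delta-\frac\pi3\Re(\tau^2S\phi)(x)+O(\delta).
\]
The smooth cutoff is an average of sharp ones with $\delta L/\ell\in[1,2]$. Hence, for some $B'=O(1/\ell)$ independent of $L_1,L_2$, the quantity \eqref{e.long} is
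\begin{equation}\label{e.long2}
\int_{L_1}^{L_2}\Big(B'-\frac1{12\pi L}\int_{\partial\Omega}V\Re(\tau^2S\phi)\,ds\Big)dL+O(\mu)+\cE(\mu).
\end{equation}

\emph{Step 3.} We turn to the short chords. For fixed $p$, we change variables from $x$ to $L=L_p$. Differentiating the condition $y=x+p/L\in\partial\Omega$ gives
\[
\Big|\frac{ds(x)}{dL}\Big|=\frac{(y-x)\cdot n(y)}{L\,|n(x)\wedge n(y)|}.
\]
Each short arc occurs twice, once for each endpoint. The short part is therefore $\int_{L_1}^{L_2}N(L)\,dL$, where
\[
N(L):=\sum_{p\ne0}\chi(|p|/\ell)\,w_L(p)\,\lambda_L(p),\qquad w_L(p):=L\,W(x,y),
\]
the points $x,y$ are the ends of the arc associated with $p$, and
\[
W(x,y):=\frac{V(x)\,(y-x)\cdot n(y)+V(y)\,(x-y)\cdot n(x)}{n(x)\wedge n(y)} .
\]
Near the diagonal, $W$ is smooth and antisymmetric, and the direction and signed length of the chord are smooth coordinates. Thus
\begin{equation}\label{e.w}
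w_L(p)=|p|\,\omega(\arg p,|p|/L),
\end{equation}
where $\omega$ is smooth, even in its second variable, and $\omega(\cdot,0)=V$. In particular $\partial_Lw_L(p)=O(|p|^3L^{-3})$. By \eqref{e.bounds}, the variation of the weights changes $N$ by $O(\mu/L_0)$ on $[L_0,4L_0]$.

The remaining variation of $N$ comes from the jumps of $\lambda_L(p)$. The curves $\partial K_L(p)$ meet only at $0$ and $p$, where they cross. So as $L$ increases, the part of $K_L(p)$ to the left of $p$ grows, while the small cap to the right shrinks. A jump occurs when a third lattice point lies on the curve. It equals the third increment, with a minus sign exactly when that point is on the short arc.

We group the jumps by lattice triangles $T$ modulo translation. Let $L_T$ be the scale of the homothet through $T$, and $\lambda(T)$ the third increment relative to the lattice points inside it. By Step 1, the same $\lambda(T)$ appears for all three sides. Hence, if $L_1,L_2$ are not jump times,
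\begin{equation}\label{e.jumps}
N(L_2)-N(L_1)=\sum_{L_1<L_T<L_2}j(T)\lambda(T)+O(\mu/L_0),\qquad j(T):=\sum_{\text{sides }p}\pm\chi(|p|/\ell)\,w_{L_T}(p).
\end{equation}

\emph{Step 4.} We discard the triangles which do not contribute. Let $r$ and $R$ be the shortest and longest sides of $T$. Then $j(T)=0$ unless $r\le2\ell$. Also $|j(T)|\le Cr$, because $\chi(|p|/\ell)w_L(p)$ is Lipschitz in $p$. If $R\le\ell$, then
\[
j(T)=L_T\big(W(x,y)+W(y,z)+W(z,x)\big),
\]
where $x,y,z\in\partial\Omega$ correspond to the vertices. The sum in parentheses is smooth and vanishes when two points coincide. So in this case $|j(T)|\le CrR^2L_0^{-2}$.

The number of triangles with $L_T\in[L_0,4L_0]$ and with $r,R$ in given dyadic ranges is at most $Cr^2R^3/L_0$. To see this, let $p$ be the shortest side, $g$ the greatest common divisor of its coordinates, and $q$ another side. The curvature bound gives $0<|p\wedge q|\le CrR^2/L_0$. So $p\wedge q$ takes at most $CrR^2/(gL_0)$ values, and each is attained by at most $CRg/r$ vectors $q$.

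By \eqref{e.bounds}, a dyadic class therefore contributes to \eqref{e.jumps} at most $CrR/L_0^3$ if $R\le\ell$, and at most $Cr/(RL_0)$ in general. Up to an error $O(\mu^{1/2}/L_0)$, we may keep only the triangles with
\begin{equation}\label{e.range}
\mu^{3/2}L_0\le r\le2\ell,\qquad\ell<R\le\mu^{1/2}L_0 .
\end{equation}
Over this range, $\sum r\cdot r^{-2}R^{-4}\le C/L_0$.

\emph{Step 5.} We evaluate the remaining sum. The vertices now lie on a short arc. Let $p,q$ be the two consecutive sides along it, with lengths $r_1,r_2$. Let $\vartheta=\arg p$, let $\varphi$ be the angle from $p$ to $q$, and put $G(s)=s\chi(s/\ell)$. The angle $\varphi$ is a smooth function of $(\vartheta,r_1/L_T,r_2/L_T)$, with leading term $\kappa(\vartheta)(r_1+r_2)/(2L_T)=O(\mu^{1/2})$. Thus \eqref{e.w} gives
\[
j(T)=V(\vartheta)\big(G(r_1)+G(r_2)-G(r_1+r_2)\big)+O(\mu^{1/2}r).
\]
If no vertex is resonant, \eqref{e.three} gives
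\[
\lambda(T)=\frac{1+O(\mu^{1/2})}{2\pi^3r_1^2r_2^2(r_1+r_2)^2}+L_0^{-6}\cE(\mu).
\]
Lebesgue measure on pairs $(p,q)\in\R^4$ is
\[
r_1r_2\,dr_1\,dr_2\,d\vartheta\,d\varphi=\big(1+O(\mu^{1/2})\big)\frac{\kappa(\vartheta)\,r_1r_2(r_1+r_2)}{2L^2}\,dr_1\,dr_2\,d\vartheta\,dL .
\]
The normal angles at the vertices have gradients $O(\mu^{-m}/L_0)$ in $(p,q)$, and their derivatives in $\vartheta$ at fixed $r_1,r_2,L$ are close to one. So at most $L_0^4\cE(\mu)$ triangles have a resonant vertex. The explicit summand is $O(\mu^{-m}L_0^{-5})$, its gradient is $O(\mu^{-m}L_0^{-6})$, and the boundary of the region of summation meets $O(\mu^{-m}L_0^3)$ unit cubes. We may thus replace the sum over $\Z^4$ by an integral, with error $L_0^{-1}\cE(\mu)$. Removing the restrictions \eqref{e.range} from the integral costs $O(\mu^{1/2}/L_0)$, as in Step 4.

Since $d\vartheta=\kappa\,ds$, the main term is
\[
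\frac1{4\pi^3}\int_{L_1}^{L_2}\frac{dL}{L^2}\int_{\partial\Omega}V\kappa^2\,ds\int_0^\infty\!\!\int_0^\infty\frac{G(r_1)+G(r_2)-G(r_1+r_2)}{r_1r_2(r_1+r_2)}\,dr_1\,dr_2 .
\]
Substitute $r_1=\xi s$ and $r_2=(1-\xi)s$. By Frullani's formula, the last double integral is
\[
\int_0^1\frac{-\xi\log\xi-(1-\xi)\log(1-\xi)}{\xi(1-\xi)}\,d\xi=\frac{\pi^2}3 .
\]
Consequently, for some constant $B''$ and almost every $L\in[L_0,4L_0]$,
\begin{equation}\label{e.short}
N(L)=B''-\frac1{12\pi L}\int_{\partial\Omega}V\kappa^2\,ds+L_0^{-1}\big(O(\mu^{1/2})+\cE(\mu)\big).
\end{equation}

\emph{Step 6.} We conclude. Choose $\ep$ so small that $\cE(\mu)$ is a negative power of $L_0$, and set $B(L_0)=B'+B''$. By \eqref{e.long2} and \eqref{e.short},
\begin{equation}\label{e.window}
\int_{L_1}^{L_2}L^2\,dI(L)=\int_{L_1}^{L_2}\Big(B(L_0)-\frac{2Q}L\Big)dL+O(L_0^{-\gamma}).
\end{equation}
Comparing the formulas for $L_0$ and $2L_0$ on $[2L_0,4L_0]$ gives $|B(2L_0)-B(L_0)|\le CL_0^{-1-\gamma}$. The terms of $N$ are $O(|p|^{-3})$, so \eqref{e.short} and dominated convergence give $B(L_0)\to B$. We may therefore replace $B(L_0)$ by $B$ in \eqref{e.window}. Integrating by parts against $L^{-2}$ and summing over dyadic intervals proves the proposition.
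\end{proof}

\section{Integration of the first variation}

It remains to recognize $Q$ as a derivative of $\cA$. This variational formula is classical, and we include the computation to fix the constant.

\begin{lemma}\label{l.var}
If a smooth family of domains moves with outer normal velocity $V$, then the derivative of $\cA$ is $\frac1{24\pi}\int_{\partial\Omega}V\big(\kappa^2+\Re(\tau^2S\phi)\big)ds$.
\end{lemma}

\begin{proof}
Normalize $\psi=\phi^{-1}$ by fixing $\psi(0)$ and requiring $\psi'(0)>0$. Its variation is $\zeta\psi'q$, where $q$ is holomorphic and $\Re q=V/|\psi'|$ on $\partial\D$. Put $Y=1+\zeta\psi''/\psi'$. The variation of $\log|\psi'|$ is $\Re(\zeta q'+Yq)$. By Green's formula and the mean value property, the derivative of $24\pi\cA$ is
\[
\int_{\partial\D}\Re(\zeta q'+Yq)\,\Re Y=\int_{\partial\D}\Re q\,\Big(\Re(\zeta Y')+\frac{1+|Y|^2}2\Big).
\]
Since $\zeta^2S\psi=\zeta Y'+\frac12(1-Y^2)$, the last parenthesis equals $\Re(\zeta^2S\psi)+(\Re Y)^2$. On the circle, $\Re Y=\kappa|\psi'|$ and $\zeta^2S\psi=|\psi'|^2\tau^2S\phi$, which gives the formula.
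\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $\Phi(K):=\int_{[0,1]^2}\log Z((K+u)\cap\Z^2)\,du$. The existence of the thermodynamic limit gives $\Phi(L\Omega)=f|\Omega|L^2+o(L^2)$ for a constant $f$.

Let $\Omega_0,\Omega_1$ satisfy \eqref{e.Omega}, with $\overline{\Omega_0}\subset\Omega_1$ and support functions $h_0,h_1$. The Minkowski combinations $\Omega_a=(1-a)\Omega_0+a\Omega_1$ move with normal velocity $V=(h_1-h_0)(n)>0$. For almost every $u$, lattice points enter $L\Omega_a+u$ one at a time, because distinct points of $\partial\Omega_a$ have distinct normals. Summing the increments and integrating in $u$ yields
\[
\Phi(L\Omega_1)-\Phi(L\Omega_0)=L^2\int_0^1I_a(L)\,da,
\]
where $I_a$ is the function of Section~\ref{s.sum} for $\Omega_a$ and $V$.

We apply Proposition~\ref{p.sum}, uniformly in $a$. The coefficient $B$ equals $\Sigma(\Omega_1)-\Sigma(\Omega_0)$, where, for a convex domain $K$ with support function $h_K$,
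\[
\Sigma(K):=\sum_{p\ne0}|p|\lambda_\infty(p)\,h_K(-ip/|p|)=\frac14\int_{\partial K}\sum_{p\ne0}\lambda_\infty(p)\,|p\cdot n|\,ds .
\]
The second equality uses the evenness of $\lambda_\infty$ and Cauchy's formula for the width. By Lemma~\ref{l.var}, the integral of $Q$ is $\cA(\Omega_1)-\cA(\Omega_0)$. The integral of $I_\infty$ must be $f(|\Omega_1|-|\Omega_0|)$, by the thermodynamic limit. Now $\cA(L\Omega)=\cA(\Omega)+\frac1{12}\log L$ by \eqref{e.A}. So the remainder
\[
\mathcal R(K):=\Phi(K)-f|K|+\Sigma(K)-\cA(K)
\]
satisfies
\begin{equation}\label{e.R}
\mathcal R(L\Omega_1)-\mathcal R(L\Omega_0)=O(L^{-\gamma}).
\end{equation}
Take first $\Omega_0=\D$ and $\Omega_1=s\D$, for which \eqref{e.R} is uniform in $1<s\le2$. Summing over dyadic scales shows that $\mathcal R(L\D)=C_0+O(L^{-\gamma})$ for a constant $C_0$. Next take $\Omega_1=\Omega$, and a small disc for $\Omega_0$. We get $\mathcal R(L\Omega)=C_0+O(L^{-\gamma})$.

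Finally, $\log\mathcal Z-\log Z$ is $\log2$ per site plus $\log\cosh\beta_c$ per bond. For $K=L\Omega$, the average number of sites is $|K|$, and the average number of bonds is
\[
|K\cap(K+1)|+|K\cap(K+i)|=2|K|-\frac12\int_{\partial K}(|n_1|+|n_2|)\,ds+O(L^{-1}).
\]
The theorem follows, with $f_b=f+\log2+2\log\cosh\beta_c$ and
\begin{equation}\label{e.fs}
f_s(n)=-\frac12(|n_1|+|n_2|)\log\cosh\beta_c-\frac14\sum_{p\ne0}\lambda_\infty(p)\,|p\cdot n| .
\end{equation}
The series converges uniformly because $\lambda_\infty(p)=O(|p|^{-4})$.
\end{proof}

\end{document}
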